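# From Newton to Boltzmann without cutoff: potentials of infinite range with double exponential decay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Boltzmann equation without angular cutoff from deterministic Newtonian dynamics in $\mathbb R^3$, in the Boltzmann–Grad scaling. The pair potential is fixed, bounded, radial and stable. Its range may be infinite, provided it decays at a double exponential rate. Convergence holds as long as the Boltzmann equation has a $C^1$ solution with Gaussian bounds. The proof follows the layered strategy of Deng, Hani and Ma. Its new part is a control of recollisions which needs no nondegeneracy of the scattering and tolerates a range growing like a power of $|\log\varepsilon|$.

## 1. The low density limit and the main result

### 1.1. The particle system

We consider point particles $z_i=(x_i,v_i)\in\mathbb R^6$ governed by
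$$\dot x_i=v_i,\qquad \dot v_i=-\frac1\varepsilon\sum_{k\ne i}\nabla\Phi\Big(\frac{x_i-x_k}{\varepsilon}\Big).\tag{1.1}$$
At time $0$ they form a Poisson process of intensity $\mu f_0$, where $\mu=\varepsilon^{-2}$ and $f_0$ is a probability density.

**Assumption 1.1.** The potential $\Phi\in C^2(\mathbb R^3)$ is radial. It is stable, meaning that $\sum_{i<k\le n}\Phi(x_i-x_k)\ge -Cn$ for all configurations. Moreover
$$|\Phi(x)|+|\nabla\Phi(x)|+|\nabla^2\Phi(x)|\le C\exp(-\exp|x|^a),\qquad a=10^5 .$$

We have not tried to lower the value of $a$.

### 1.2. The Boltzmann equation

Let $w=v-v_*$ and $b\in w^\perp$. Consider the solution of $\ddot y=-2\nabla\Phi(y)$ asymptotic to $b+tw$ as $t\to-\infty$. For almost every $(b,w)$ it leaves with a velocity $w'$, and $|w'|=|w|$. Set $v'=v+(w'-w)/2$ and $v_*'=v_*-(w'-w)/2$. The limiting equation is
$$\partial_tf+v\cdot\nabla_xf=Q(f,f),\qquad Q(g,h)=\int_{\mathbb R^3}\int_{w^\perp}|w|\,\big(g(v'_*)h(v')-g(v_*)h(v)\big)\,db\,dv_* .\tag{1.2}$$
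The impact parameter ranges over a whole plane, so the gain and loss terms diverge separately. However,
$$|w'-w|\le Ce^{-|b|}\qquad\text{for large }|b|.\tag{1.3}$$
This is obvious if $|w|\le e^{-|b|}$, and otherwise the orbit is a small perturbation of a straight line. Thus $Q$ is well defined on $C^1$ functions with Gaussian bounds.

### 1.3. Statement of the result

**Theorem 1.** *Let $\Phi$ satisfy Assumption 1.1. Let $f\ge0$ be a $C^1$ solution of (1.2) on $[0,T]$ with datum $f_0$. Assume that, for some $\beta>0$,*
$$|f|+|\nabla_{x,v}f|\le Ce^{-4\beta|v|^2},\qquad f_0\le C\langle x\rangle^{-4}e^{-4\beta|v|^2}.$$
*Then, for every $t\in[0,T]$ and every compactly supported Lipschitz function $\varphi$, there is $C'$ such that for small $\varepsilon$*
$$\mathbb E\,\Big|\frac1\mu\sum_i\varphi(z_i(t))-\int\varphi f(t)\,dz\Big|\le C'|\log\varepsilon|^{-1/2000}.$$

**Remark 1.2.** The number of particles divided by $\mu$ has bounded moments. Hence the rescaled correlation function of each order $k$ converges weakly to $f(t)^{\otimes k}$.

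**Remark 1.3.** Such solutions exist for data far from equilibrium. Take $f_0=e^{-|x|^2-|v|^2}h_0$, with $h_0$ bounded and holomorphic in a strip around $\mathbb R^6$, and $h_0\ge c>0$ on $\mathbb R^6$. Write $f(t,y+tv,v)=e^{-|y|^2-|v|^2}h(t,y,v)$. Collisions preserve the product of the two Gaussians and act on $(y,v)$ by real shifts of size $O(|w'-w|)$. Also $\sup_w\int|w||w'-w|\,db<\infty$. The equation for $h$ therefore loses at most one derivative on strips, and the abstract Cauchy–Kowalevskaya theorem [Ni] gives a positive local solution.

### 1.4. Background and references

The short-time limit goes back to Lanford [La] for hard spheres and to King [Ki] for potentials. Gallagher, Saint-Raymond and Texier [GST] gave a complete proof for a class of repulsive potentials, and Pulvirenti, Saffirio and Simonella [PSS] treated stable ones. Deng, Hani and Ma [DHM] reached the whole lifespan of the Boltzmann solution for hard spheres. Their result was extended to potentials in [OA] and by Deng, Jiang and Wu [DJW]. In all these works the interaction has compact support. Removing this restriction is one of the problems which conclude [GST].

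The results we know without cutoff are linear.

- Desvillettes and Pulvirenti [DP] treat a Lorentz gas with a truncated potential.
- Le Bihan [LB] treats equilibrium fluctuations, with a range $o((\log\log\mu)^{1/6})$.
- Ayi [Ay] treats a tagged particle near equilibrium, for an untruncated potential with *triple* exponential decay.

Theorem 1 is nonlinear, is not restricted to short times, and allows a slower decay than [Ay].

Several of our tools are borrowed. Time layers, a modified dynamics and the propagation of centered correlations come from [DHM]; the centering appears in [PS]. Integration over rigid translations of clusters is from [BGSS]. Inclusion–exclusion by generations, a single energy bound for a whole history, and rotation of the impact parameter are used in [OA]. Lemma 3.1(ii) is a version of the two-collision estimate of [DHM2]. Step 3 of Section 4 adapts the cancellation lemma of [ADVW].

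### 1.5. New contributions

The tail of $\Phi$ can be discarded beyond a radius $R$ which is a small power of $|\log\varepsilon|$. A particle then has about $R^2$ encounters per unit time. Most of them are extremely weak, but later collisions may amplify them. Two arguments deal with this situation.

- We obtain **one small factor for many recollisions simultaneously**, using Galilean invariance alone (Section 6). This works once the dynamics is pruned so that descendants of large clusters cannot gather in large numbers.
- We show that **the pruning does not occur** with high probability (Section 8). One recollision saves $\varepsilon^2$, which exactly offsets the number of particles. A second saving is needed, and we obtain it without any assumption on the deflection angle.

## 2. The pruned dynamics

### 2.1. Parameters and removal of the tail

Since $T$ may be decreased, it suffices to treat $t=T$. Constants depend on $\Phi$, $f$ and $T$, and $\varepsilon$ is small. We set
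$$\ell=|\log\varepsilon|,\quad L=\lceil\ell^{0.001}\rceil,\quad \tau=T/L,\quad t_j=j\tau,\quad R=\ell^{2/a},\quad\lambda=\ell^{0.51},$$
$$K_j=\lceil\ell\rceil^{4(L+1-j)},\qquad K=K_0^2 .$$
Then $R\le L^{1/50}$, $C^L\le K$ and $\log K\le\ell^{0.002}$. The interval $[t_{j-1},t_j]$ is called *window $j$*.

Let $\Phi_R$ be a smooth radial truncation of $\Phi$, equal to $\Phi$ for $|x|\le R-1$ and to $0$ for $|x|\ge R$.

**Lemma 2.1.** *If there are at most $2\mu$ particles, the trajectories generated by $\Phi$ and by $\Phi_R$ stay within $\varepsilon$ of each other on $[0,T]$.*

*Proof.* In the supremum norm, both vector fields are $C\varepsilon^{-4}$-Lipschitz, and they differ by at most $C\varepsilon^{-3}\exp(-e^{\ell^2/2})$. Gronwall's lemma concludes. ∎

### 2.2. Clusters and polymers

Two particles are *in contact* if their distance is at most $R\varepsilon$. Each particle carries a *flag* in $\{0,1\}$, initially $0$.

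At the start of a window, each particle is a cluster by itself. We first examine the pairs already in contact, by increasing distance. We regard this as a fictitious time interval of length $R\varepsilon$. Then time runs, and the particles move under $\Phi_R$. Two clusters merge when they come into contact. The merged cluster is *removed* at once in each of the following cases:

- **(R1)** it has more than $\ell^2$ particles;
- **(R2)** it is formed in the fictitious interval and has more than $10$ particles;
- **(R3)** at least $\lambda$ of its particles were flagged at the start of the window.

At the end of the window, we flag all particles of a surviving cluster if it has at least $\lambda$ particles or contains a flagged particle. Let $X_j$ be the resulting configuration at time $t_j$. Simultaneous mergers occur on a Lebesgue null set. We discard it, since all our measures are absolutely continuous.

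A *polymer* is a set of particles which, evolving alone in a window, ends as one cluster, surviving or removed. Its initial states are its *inputs*. If it survives, its final states are its *outputs*. Two disjoint polymers are *compatible* if they have no contact while both are present. By induction on the mergers, the final clusters of a configuration form its unique partition into pairwise compatible polymers.

A polymer has at most $2\ell^2$ particles and at most $2\lambda$ flagged inputs. We continue a removed polymer along its own Newtonian flow, so that all flows preserve volume. By (R2), its initial potential energy is $O(n)$, where $n$ is its size. By stability, which $\Phi_R$ inherits on sets of this size,
$$\sum|v_i(u)|^2\le\sum|v_i(t_{j-1})|^2+Cn\qquad\text{throughout the window.}\tag{2.1}$$

### 2.3. Cascades

A *cascade* is a finite sequence $\mathcal C_0,\mathcal C_1,\dots$ of families of polymers, all disjoint, with the following properties.

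- The members of each family are pairwise compatible.
- Each member of $\mathcal C_{i+1}$ is incompatible with some member of $\mathcal C_i$.
- The members of $\mathcal C_0$ survive. Some of their particles are designated as *roots*, at least one in each member.

The sign of a cascade is $(-1)^{|\mathcal C_1|+|\mathcal C_2|+\cdots}$. Its size is its number of particles.

**Lemma 2.2.** *Let $\Psi$ be a bounded function of $k$ states, and let $M\ge2\ell^2k$. The sum of $\Psi$ over distinct $k$-tuples of $X_j$ equals the signed sum of $\Psi(\text{root outputs})$ over the cascades in $X_{j-1}$ with $k$ ordered roots and size at most $M$, plus a remainder. The remainder is at most $\|\Psi\|_\infty$ times the number of cascades with $k$ ordered roots and size in $(M,M+2\ell^2]$.*

*Proof.* Let $A(Y,\mathcal C)$ be the indicator that every cluster of $Y$ is compatible with every member of $\mathcal C$. A compatible family $\mathcal C$ consists of clusters of $X$ exactly when $A(X\setminus\bigcup\mathcal C,\mathcal C)=1$. We start from the family $\mathcal C_0$ of clusters containing the roots, and iterate
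$$A(Y,\mathcal C)=\sum_{S\subset O}(-1)^{|S|},$$
where $O$ is the set of clusters of $Y$ incompatible with some member of $\mathcal C$. At each step, the condition that $S$ consists of clusters of $Y$ is expressed by $A(Y\setminus\bigcup S,S)$.

We stop at those $S$ which bring the total size above $M$. Fix $P\in O$ and pair $S$ with $S\triangle\{P\}$. Among the stopped terms, only those with total size in $(M,M+2\ell^2]$ can remain unpaired. ∎

## 3. Encounters between rigid bodies

A *body* is a set of particles whose trajectories, at the times under consideration, depend only on their own states at a reference time. These trajectories are Galilean covariant. The position of one body relative to another therefore consists of a translation and a boost.

**Lemma 3.1.** *Consider two bodies and one particle in each.*

*(i) Fix the velocities. The translations for which the two particles first come within distance $r$ during $du$ have measure at most $Cr^2|v(u)-\tilde v(u)|\,du$. This measure is invariant under rotation of the entry point about the relative velocity. The translations for which their initial distance lies in $d\rho\subset[0,r]$ have measure at most $Cr^2d\rho$.*

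*(ii) Assume that all relative speeds are at most $V$, and that the two particles are within $r$ at a given time $u$. Take two further paths, one attached to each body. Suppose they come within $r'\in[r,V]$ at a time $u'$ with $|u-u'|\ge G$. Then the boost lies in a set of measure at most $CVr'^2G^{-3}$, which does not depend on the offset of the two particles at time $u$.*

*Proof.* Part (i) is the flux formula on a sphere. For (ii), there are $CV/r'$ ways of fixing $u'$ up to $r'/V$. Each confines the boost to a ball of radius $Cr'/G$. ∎

We encode a cascade by *links*. Choose a direction of time. The *real links* are the contacts which first join two parts of the same polymer. In addition, each member of $\mathcal C_{i+1}$ receives one *virtual link*, which is a contact with a member of $\mathcal C_i$. The links form a forest. Together with their types and the roots, they determine the cascade. Contacts present at the starting end of a window are counted in a fictitious interval, using the last assertion of (i).

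## 4. The one-particle density

We give $f_0$ the flag $0$ and define signed densities $f_j$ on $\mathbb R^6\times\{0,1\}$ recursively. The density $f_j$ is the signed sum, over one-root cascades in window $j$, of the law of the root output. Every input has density $f_{j-1}$, and a cascade with $m$ further particles has the factor $\mu^m/m!$.

Let $\bar f_j$ be the sum over both flags, and let $f_j^1$ be the flagged part. Put
$$\|g\|_\theta=\sup e^{\theta|v|^2}|g|,\qquad \kappa=\beta/L,\qquad \beta_j=2\beta-j\kappa .$$

**Lemma 4.1.** *Let $m\ge1$ and $\theta\in[\beta,4\beta]$. The cascades with $m$ further particles and input densities $g_0,\dots,g_m$ contribute in absolute value at most*
$$(CR^2\tau)^m(1+|v|^2/m)^{m/2}e^{-\theta|v|^2}\prod_i\|g_i\|_\theta .$$

*Proof.* We use final states as variables, and fix the root at $(x,v)$. Suppose that the maximum of $\sum|v_i|^2$ over the window lies in $|v|^2+[e-1,e)$, with $e\in\mathbb N$. By (2.1), the Gaussian factors are at most $C^me^{-\theta(|v|^2+e)}$. The $m$ final velocities range over a set of volume $(Ce/m)^{3m/2}$.

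Going backward in time, each link joins two bodies, and we integrate over their relative translation. With $\mathcal E=|v|^2+e+m$, the sum of relative speeds over all pairs is at most $Cm^{3/2}\mathcal E^{1/2}$. Summing over pairs and types, and integrating over ordered times, gives
$$(CR^2\varepsilon^2\tau m^{3/2}\mathcal E^{1/2})^m/m!\,.$$
It remains to multiply by $\mu^m/m!$ and to sum over $e$. ∎

**Proposition 4.2.** *For $j\le L$,*
$$\|\bar f_j-f(t_j)\|_{\beta_j}\le R^6/L,\qquad\|f_j^1\|_{\beta_j}\le e^{-\lambda},\qquad\|\langle x\rangle^4f_j\|_{\beta_j}+\|\nabla_xf_j\|_{\beta_j}\le C^{j+1}.$$

*Proof.* We argue by induction on $j$.

*Step 1: rough bounds.* We have $(1+|v|^2/m)^{m/2}\le(CL)^{m/2}e^{\kappa|v|^2/2}$. After a loss $\kappa$ in the exponent, the term of order $m$ is therefore at most $(CR^2L^{-1/2})^m$.

The expansion is multilinear and commutes with translations, and the root moves by at most $\tau\mathcal E^{1/2}$. This gives the third bound. A flagged output requires a flagged input or $m\ge\lambda-1$. Hence
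$$\|f^1_j\|_{\beta_j}\le C\|f^1_{j-1}\|_{\beta_{j-1}}+L^{-(\lambda-1)/3},$$
which gives the second bound.

*Step 2: consistency.* Let $S_u$ denote free transport. Let $Q_R$ be the collision operator of $\Phi_R$, with $|b|\le R$, and set
$$\mathcal G(g)=S_\tau g+\int_0^\tau S_{\tau-u}Q_R(S_ug,S_ug)\,du .$$
The terms with $m\le1$ in $\bar f_j$ equal $\mathcal G(\bar f_{j-1})+O(\varepsilon^{1/4})$ in the norm $\|\cdot\|_{\beta_j}$. Indeed, speeds above $\ell$ are negligible. By Liouville's theorem, the pairs in contact at an endpoint of the window, or at a multiple of $\varepsilon^{1/2}$, contribute $O(\varepsilon^{1/2}\ell^C)$. All other encounters are complete and last less than $\varepsilon^{1/2}$. For them, the flux formula and the bound on $\nabla_xf_{j-1}$ give the claim.

Next, $\|Q(f,f)-Q_R(f,f)\|_{3\beta}\le C\tau$. For $|b|\ge R$ this follows from (1.3). For $|b|\le R$ we may assume $\varepsilon\le|w|\le\ell$. By Liouville's theorem, the orbits of $\Phi_R$ which spend more than $1/\varepsilon$ in the ball of radius $R$ have flux $O(\varepsilon R^3\ell^3)$. For the others, Gronwall's lemma shows that the two values of $w'$ differ by at most $\varepsilon$. Duhamel's formula now gives
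$$\|f(t_j)-\mathcal G(f(t_{j-1}))\|_{2\beta}\le CR^4\tau^2 .$$

*Step 3: stability, uniformly in $R$.* Let $F=S_uf(t_{j-1})$, $\theta=\beta_{j-1}$ and $b_0=(\log R)^{1/8}$. Let $\nu=\iint_{|b|\le R}|w|F(v_*)\,db\,dv_*$, which is nonnegative. We claim that if $\|h\|_\theta\le1$, then
$$|Q_R(F,h)+\nu h|+|Q_R(h,F)|\le\Big(\nu+Cb_0^2(1+|v|)+CR^{-2}(1+|v|^2)\Big)e^{-\theta|v|^2}.\tag{4.1}$$
Call a collision *weak* if $|b|\ge b_0$ and $R^{-1}\le|w|\le R^4$. Estimating the other collisions in absolute value gives the last two terms of (4.1).

For a weak collision, the deflection angle $\phi(|b|,|w|)$ and its derivative in $|w|$ are $O(R^{-100})$. This follows from Assumption 1.1 and the variational equation, because the orbit crosses the ball in time $O(R^2)$ and stays outside the ball of radius $b_0/2$. Up to an admissible error, we may therefore replace $F(v_*')e^{-\theta|v'|^2}$ by $F(v_*)e^{-\theta|v|^2}$ in $Q_R(F,h)$, and $F(v')$ by $F(v)$ in $Q_R(h,F)$.

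It remains to estimate $F(v)\iint_{\rm weak}|w|\,(h(v_*')-h(v_*))$. Let $\bar h(r)$ be the mean of $h$ over the sphere of radius $r$ about $v$. Since $|v-v_*'|=|w|\cos(\phi/2)$, rotational symmetry turns the integral into a constant times
$$\int_{b_0}^R\rho\,d\rho\int_{1/R}^{R^4}r^3\Big(\bar h\big(r\cos(\phi/2)\big)-\bar h(r)\Big)\,dr .$$
The map $r\mapsto r\cos(\phi/2)$ is $O(R^{-90})$-close to the identity in $C^1$. Changing variables bounds this integral by $R^{-50}$, which proves (4.1).

*Step 4: conclusion.* Put $h_j=\bar f_j-f(t_j)$. Along the characteristic ending at $(x,v)$, let $\bar\nu=\int_0^\tau\nu\,du$. Then
$$|1-\bar\nu|+\bar\nu\le1+\bar\nu^2\le1+CR^4\tau^2(1+|v|^2).$$
The term quadratic in $h_{j-1}$ is harmless, because $R^2\|h_{j-1}\|_{\beta_{j-1}}\le1$.

Consider the terms with $m\ge2$. By Lemma 4.1, those with all inputs equal to $f(t_{j-1})$ are $O(R^4\tau^2)$, and those involving $f^1_{j-1}$ are negligible. The others are at most
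$$C\|h_{j-1}\|_{\beta_{j-1}}\big(R^4\tau^2(1+|v|^2)+R^6L^{-3/2}e^{\kappa|v|^2}\big)e^{-\beta_{j-1}|v|^2}.$$
Using $Cb_0^2\tau|v|\le\kappa|v|^2/2+Cb_0^4\tau$, we obtain
$$\|h_j\|_{\beta_j}\le(1+Cb_0^4\tau)\|h_{j-1}\|_{\beta_{j-1}}+CR^4\tau^2 .$$
Since $e^{Cb_0^4}\le R$, the first bound follows. ∎

## 5. Diagrams

### 5.1. Centered correlations

Let $\rho^j_k$ be the factorial moment densities of $X_j$, divided by $\mu^k$. Define
$$E^j_H=\sum_{I\subset H}(-1)^{|H\setminus I|}\rho^j_I\,f_j^{\otimes(H\setminus I)},\qquad\text{so that}\qquad\rho^j_A=\sum_{H\subset A}E^j_H\,f_j^{\otimes(A\setminus H)} .$$
We have $E^0_H=0$ for $H\ne\emptyset$.

Into the first formula we insert Lemma 2.2, the definition of $f_j$, and the second formula at time $t_{j-1}$. Each resulting term is a *layer*. It consists of:

- a subset $I\subset H$ and a cascade with roots $I$;
- a one-root cascade for each $i\in H\setminus I$;
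- a set of *marked inputs* in the first cascade.

The marked inputs carry $E^{j-1}$, and the other inputs carry $f_{j-1}$. The roots are also called *marked outputs*. The *gates* of a layer are the classes of its polymers connected through incompatibility. We add virtual links, of a third type, so that the links span each gate by a tree.

We keep only the layers of size at most $K_{j-1}/2$. Call a root *idle* if its gate contains no other root and no marked input. That gate is then a one-root cascade, compatible with everything else. Moving the first idle root into or out of $I$ changes the sign, and preserves the size and the gates. Hence the layers with an idle root cancel, and we may assume:
$$\text{every gate has a marked output, and has either a second one or a marked input.}\tag{5.1}$$
Iterating down to time $0$ defines an approximation $\widetilde E^j_H$ for $|H|\le K_j$.

A *diagram* consists of such layers in windows $1,\dots,J$, together with a *top* in window $J+1$. The top has at most $K_J$ particles. It is a cascade with $p$ roots, or a single polymer (then $p=1$), or a set of $p\le2$ marked free particles. Let $H_j$ be the set of marked outputs of window $j$. These are the marked inputs of window $j+1$.

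We write $n\le K$ for the total number of particles, and $\sigma=\max_j|H_j|$. Window $j$ contains $n_j$ particles, of which $m_j=n_j-|H_j|$ leave the diagram at its end (with $H_{J+1}=\emptyset$). Thus $\sum n_j\le n+L\sigma$. The links divide the diagram into $\mathfrak c\le p$ components.

The *weight* of a diagram is $\mu^n/\prod m_j!$ times the integral of the product of the densities $|f_j|$ of the unmarked inputs, over the configurations which realize it.

### 5.2. Sweeps

We extend each particle by free flight before and after its presence in the diagram. By Liouville's theorem, we may use the states at any time $u$ as variables.

Let $\mathcal E$ be the least integer bounding both $n$ and $\sup_u\sum_i|v_i(u)|^2$. By (2.1) and Proposition 4.2, the product of densities is at most $C^{n+L\sigma}e^{-\beta\mathcal E}$. In each component we also use the spatial decay of one input. It integrates the global translation at a cost $C^L$.

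A *sweep* from $u$ examines the links in time order away from $u$, and may alternate between the two directions. Real links are defined in the direction of the sweep. Initially each particle is a body. A link joining two bodies is integrated by Lemma 3.1(i), and the two bodies merge. The constraints of the other links are dropped.

We shall also use *loop sweeps*. Let $e$ be a contact in a top consisting of one polymer, at time $t_e>u$. Suppose that its ends are not connected by the contacts in $[u,t_e)$, but become connected once the links below $u$ are added. We proceed as follows.

1. Sweep upward, stopping just before $t_e$.
2. Sweep downward, stopping just before the link which would join the bodies containing the ends of $e$.
3. Merge these two bodies through $e$, and impose that link on their boost by Lemma 3.1(ii).
4. Resume the sweep.

Up to powers of $K$ and $\mathcal E$, a loop sweep saves the factor
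$$\varepsilon^2(t_e-u)^{-3}.\tag{5.2}$$

**Proposition 5.1.** *The diagrams with given $n,\sigma,p,\mathfrak c$ have total weight at most*
$$\mu^{\mathfrak c}K^{CL(\sigma+p)}L^{-n/3}.$$
*This bound can be improved in two situations.*

*(a) If $q$ links of the top must occur in a given interval of length $\delta$, it may be multiplied by $(\delta L)^q$.*

*(b) If a loop sweep from $t_J$ is available with $t_e-t_J\ge G$, it may be multiplied by $\varepsilon^2G^{-3}$.*

*Proof.* Choosing the sizes, marked sets, flags and subsets $I$ costs $C^nK^{CL(\sigma+p)}$. We sweep from $t_J$, first through the top and then downward.

In a window $j\le J$, only particles of $H_j$ can be connected beforehand. So at most $\sigma$ links fail to join two bodies, and we list them at a cost $K^{C\sigma}$. The interaction carried by a listed real link is switched on as soon as its ends lie in one body. The links already examined then determine the dynamics of each body.

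The number $m'_j$ of remaining links satisfies $n_j-2\sigma-p\le m_j'\le n_j$, and $\sum m_j'=n-\mathfrak c$. As in Lemma 4.1, these links and the factor $1/m_j!$ contribute
$$\frac{(CR^2\varepsilon^2\tau n_j^{3/2}\mathcal E^{1/2})^{m_j'}}{m_j'!\,m_j!}\le C^{n_j}K^{C(\sigma+p)}\big(R^2\varepsilon^2\tau(\mathcal E/n_j)^{1/2}\big)^{m_j'} .$$
By concavity of the logarithm, $\prod_j(n/n_j)^{m_j'}\le(CL)^n$. The velocities range over a set of volume $(C\mathcal E/n)^{3n/2}$. Summing over $\mathcal E$ gives
$$\mu^{\mathfrak c}K^{CL(\sigma+p)}(CR^2L^{-1/2})^n .$$
This proves the first bound, with room for further factors $C^n$. Part (a) follows by restricting the ordered time integrals.

For (b), fix in advance the particle sets of the two bodies joined by $e$, at a cost $3^n$. Until they are joined, measure the velocities in each set relative to its mean velocity. This does not increase the energy, and it makes the earlier integrations independent of the relative boost. Lemma 3.1(ii) then restricts that boost, and the later integrations are bounded as before. ∎

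We also need a cruder estimate. Put $V=2\mathcal E^{1/2}$ and $\alpha=(KV)^{10}\varepsilon^2$. From the energy bound, we retain only that relative speeds are at most $V$. The relative Galilean positions of two bodies which satisfy a link then have measure at most $\alpha$.

All combinatorial data, including the order of the links, can be fixed at a cost $K^{C(n+L\sigma)}$. Suppose that, for fixed data, the configurations of a connected diagram have measure at most $\alpha^{n-1}\omega$ modulo Galilean transformations. Summing over $\mathcal E$, we bound the total weight by
$$\mu K^{C(n+L\sigma)}\,\omega .\tag{5.3}$$
Here it suffices to obtain the saving $\omega$ from a subset of the particles. Indeed, a sweep in which that subset counts as one body integrates each other particle at a cost $\alpha$.

## 6. Elimination of many recollisions

### 6.1. A geometrical lemma

Set $\eta=\varepsilon^{1/11}$. Consider a rooted binary tree whose $N$ leaves are bodies, and a forest $F$ on these leaves. Each node carries a Galilean invariant constraint on the leaves below it. Each edge of $F$ carries one on its two ends.

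We assume the following bounds. In each, one subtree is moved rigidly while everything else is fixed.

- **(T1)** Its positions satisfying the constraint of its parent node have measure at most $\alpha$.
- **(T2)** Its positions satisfying the constraint of an edge of $F$ leaving it have measure at most $\alpha\eta^{-1/4}$.
- **(T3)** Its positions satisfying both have measure at most $\alpha\eta$.
- **(T4)** Its positions relative to any fixed leaf are confined to a set of measure $\alpha\mu$.

**Lemma 6.1.** *Modulo a global Galilean transformation, the positions of the leaves satisfying all constraints have measure at most $\alpha^{N-1}\eta^{c|F|/\log(2N)}$, with $c>0$ universal. The same holds if some nodes carry no constraint, with an extra factor $\mu^2$ for each.*

*Proof.* Suppose that some leaves are *pinned*, that is, fixed. Suppose that some others are *anchored*, that is, joined by a chosen edge of $F$ to a fixed leaf. Consider a subtree $B$ with $i$ pinned and $k$ anchored leaves.

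If $i=0$ and $k\le1$, we call $B$ *rigid*. By (T1), it has measure at most $\alpha^{|B|-1}$ modulo its own position. For every other subtree, we claim that the unpinned leaves have measure at most
$$\alpha^{|B|-i}\eta^{k/4}.\tag{6.1}$$
This follows by induction on the tree, according to the nature of the two children.

- If neither child is rigid, we drop the node constraint.
- If exactly one is rigid, we place it last. We use (T1) if it has no anchor, and (T3) if it has one.
- If both are rigid, each has one anchor. We place one by (T2) and the other by (T3), which saves $\eta^{3/4}$.

Let $\Delta$ be a large constant. At most $2|F|/\Delta$ leaves have degree at least $\Delta$ in $F$.

Suppose first that half of the edges meet such leaves. We pin these leaves, at a cost $\mu=\eta^{-22}$ each by (T4). Since $F$ is a forest, at least $|F|/2-2|F|/\Delta$ other leaves can be anchored to them. For $\Delta$ large, (6.1) saves $\eta^{c|F|}$.

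Otherwise $F$ contains a matching with at least $|F|/(4\Delta)$ edges. At each node, call the child with fewer leaves the right child. The level of a node is the number of right turns above it, and is at most $\log_2N$. Assign each edge of the matching to the lowest common ancestor of its ends. Keep only the level which receives the most edges.

The right subtrees of the nodes of that level are disjoint, and contain no node of that level. We integrate from the leaves upward. At a node which receives $k\ge1$ kept edges, we fix the left subtree and anchor the $k$ ends lying in the right subtree. We apply (T3) if $k=1$, and (6.1) if $k\ge2$. This saves $\eta^{k/4}$. At the other nodes we use (T1).

Finally, by (T2) and (T4), a node without constraint satisfies (T1) and (T3) up to a factor $\mu^2$. Each node is used at most once. ∎

### 6.2. Application to diagrams

Consider a connected diagram, cut at time $t_j$. Let $\gamma_j$ be the number of components of its lower part. Among the components formed by real links only, let $c_j^-$ count those of the lower part which meet $H_j$. Let $c_j^+$ count those of the upper part which meet $H_j$.

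Call a polymer a *splitter* if it has at least two marked outputs, and a *merger* if it has at least two marked inputs. Define:

- $d^-$, the maximum over $j$ of $c_j^--\gamma_j$ and of the number of splitters in window $j$;
- $d^+$, the maximum over $j$ of $c_j^+-p$ and of the number of mergers in window $j$.

By (5.1), each lower component meets $H_j$. It also contains a gate with no marked input and at least two marked outputs. Such a gate, in window $i$, either contains a splitter or contributes to $c_i^--\gamma_i$. Therefore
$$\gamma_j\le2Ld^- .\tag{6.2}$$

**Lemma 6.2.** *We have $\sigma\le p+CL\lambda(d^-+d^+)$.*

*Proof.* Consider the multigraph whose vertices are the polymers and whose edges are the marked lines. Cut it at a time where $|H_j|=\sigma$, and contract the real components on each side. This shows that its cycle rank is at least $\sigma-c_j^--c_j^+$.

Call splitters and mergers *branch vertices*. There are at most $L(d^-+d^+)$ of them. Every other vertex has at most one marked input and one marked output. The cycle rank is thus at most the number of paths which join two branch vertices through other vertices. Each such path goes upward in time.

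If its lower end has fewer than $\lambda$ particles, that end starts at most $\lambda$ paths. Otherwise the path is flagged, and at most $2\lambda$ flagged paths enter any polymer. So there are at most $3\lambda L(d^-+d^+)$ paths. We conclude by (6.2). ∎

**Proposition 6.3.** *(a) For $p=1$, the diagrams with given $n,\sigma,d^-$ have total weight at most*
$$\mu K^{C(n+L\sigma)}\exp(-c\,\ell\,d^-/\log K).$$
*(b) For any $p$, the diagrams with given $n,\sigma$ have total weight at most*
$$\mu^{Cp}\,2^{-n}\exp(-\sigma\ell^{0.45}).$$

*Proof.* We treat each component separately. At a cut $t_j$ realizing $d^-$, we construct bodies and a forest with $d^-$ edges.

If $d^-=c_j^--\gamma_j$, start from the real components of the lower part. Use virtual links to absorb those which do not meet $H_j$. This leaves $c_j^-$ bodies. Among the remaining virtual links, choose a spanning forest $F$ of each lower component.

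If $d^-$ counts splitters, sweep each splitter backward from $t_j$. Stop just before two parts containing marked outputs would be joined. These two parts are bodies, and the contact about to join them is an edge of $F$. Each remaining particle of $H_j$ is a body by itself.

In both cases a body with $k$ particles has internal measure at most $\alpha^{k-1}$. We take as leaves these bodies and the particles which enter the diagram at or after $t_j$. The upward sweep from $t_j$ arranges them in at most $p$ binary trees. We join these trees by nodes without constraint.

Conditions (T1) and (T2) follow from Lemma 3.1(i). Condition (T4) holds because a component has diameter at most $CnV$. For (T3), note that node constraints occur after $t_j$ and edges of $F$ before $t_j$. If the edge occurs within $\varepsilon^{1/10}$ of $t_j$, it saves $\varepsilon^{1/10}$ by itself. Otherwise Lemma 3.1(ii) saves $\varepsilon^{1.7}$.

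Lemma 6.1 now gives (5.3) with
$$\omega=\mu^{2(p-1)}\eta^{cd^-/\log K},$$
which proves (a).

The same construction applies with time reversed, using mergers and upper real components. The downward sweep produces at most $\gamma_j$ trees. By (6.2), we may therefore also take
$$\omega=\mu^{4Ld^-}\eta^{cd^+/\log K}.$$
We use this second choice if $d^+\ge C'L(\log K)\,d^-$, with $C'$ large, and the first choice otherwise. By Lemma 6.2,
$$\omega\le\mu^{2p}\exp\Big(-\frac{c\,\ell\,(\sigma-p)}{L^2\lambda\log^2K}\Big)\le\mu^{Cp}\exp(-\sigma\ell^{0.48}).$$
If $n<\sigma\ell^{0.46}$, this and (5.3) give (b). If $n\ge\sigma\ell^{0.46}$, then (b) follows from Proposition 5.1. ∎

## 7. Validity of the truncated expansion

We set $K_{-1}=\infty$.

**Proposition 7.1.** *For $|H|\le K_j$,*
$$\|E^j_H-\widetilde E^j_H\|_{L^1}\le e^{-K_{j-1}/10}.$$
*Consequently, the expected number of tops of a given kind in $X_j$ is at most the total weight of the corresponding diagrams, plus $e^{-K_{j-1}/20}$.*

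*Proof.* The combinatorial factors, powers of $\mu$ and $L^1$ norms attached to one layer or top with at most $K_j$ particles total at most $e^{C\ell K_j}$. Since $K_{j-1}\ge\ell^4K_j$, the first assertion implies the second.

We prove the first by induction, the case $j=0$ being trivial. The errors inherited from time $t_{j-1}$ contribute at most $e^{-K_{j-2}/20}$. It remains to estimate the truncation in window $j$.

Let $k=|H|$. Fix $I$ and the total size $s$ of the one-root cascades. By Step 1 of Proposition 4.2, these cascades have total $L^1$ norm at most $\mu^{Ck}2^{-s}$.

If $s\le K_{j-1}/4$, we apply Lemma 2.2 with $M=K_{j-1}/2-s$. The remainder counts cascades in $X_{j-1}$ whose size lies between $K_{j-1}/4$ and $K_{j-1}$. By the induction hypothesis and Proposition 6.3(b), their expected number is at most $\mu^{Ck}2^{-K_{j-1}/4}$.

If $s>K_{j-1}/4$, we estimate the exact term and the retained terms separately. We use $\|\rho^j_I\|_{L^1}\le1$ for the first and Proposition 6.3(b) for the others. The factor $2^{-s}$ then gives the same bound.

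Since $k\le K_j$, the total error is at most $e^{-K_{j-1}/10}$. ∎

## 8. Elimination of the pruning

**Proposition 8.1.** *The probability that some cluster is removed before time $T$ is at most $\exp(-\ell^{1/2})$.*

By Proposition 7.1, it suffices to bound the weight of the diagrams whose top is a removed polymer. These diagrams are connected. A class of them is called *negligible* if its total weight is at most $\exp(-\ell^{0.55})$. We put $s=t_J$ and
$$\delta_1=\exp(-\ell^{1/2}),\qquad\delta_2=\exp(-\ell^{0.7}),\qquad\Lambda=\exp(\ell^{0.8}).$$

### 8.1. Reduction to small diagrams with many loops

By Proposition 6.3(b), we may assume $\sigma\le\ell^{0.56}$. Proposition 5.1 then gives the bound $\mu\exp(\ell^{0.57})L^{-n/3}$. The following classes are therefore negligible.

- Diagrams with $n\ge\ell^{1.1}$. These include removals by (R1).
- Removals by (R2), by Proposition 5.1(a) with $q=10$ and $\delta=R\varepsilon$.
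- Diagrams in which $\lambda/10$ links of the top occur within some interval of length $\delta_1$, again by Proposition 5.1(a).
- Diagrams whose top has $\lambda/2$ flagged unmarked inputs. These inputs supply the factor $e^{-\lambda^2/2}$.
- Diagrams with $\gamma_J\ge\lambda/10$, by (6.2) and Proposition 6.3(a).

We are left with removals by (R3) for which $|H_J|\ge\lambda/2$ and $\gamma_J\le\lambda/10$.

Call a contact in the top *returning* if its ends are already connected by the links below $s$ and the earlier contacts of the top. Exactly $|H_J|-\gamma_J\ge0.4\lambda$ of the forward links of the top are returning. Let $e_*$ be the last of them, at time $t_*$. At least $\lambda/5$ of them lie in $[s+\delta_1,t_*-\delta_1]$.

A loop sweep at $e_*$ is available from any $u\in[s,t_*-\delta_1/2]$. By Proposition 5.1(b), we may now assume $n\le\ell^{0.59}$. The Gaussian factor also allows us to assume $\mathcal E\le\ell^2$. From here on we use (5.3), whose prefactor is at most $\mu\exp(\ell^{0.6})$.

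### 8.2. Reduction to isolated binary collisions

Three events in the top during $[s,t_*-\delta_1/2]$ are negligible. For each, we perform the loop sweep at $e_*$ from a suitable grid time $u$. This saves $\varepsilon^2\delta_1^{-3}$, and the first mergers of the sweep provide a further saving.

1. *Two different pairs are in contact at times within $\delta_2$ of each other.* Take a grid of mesh $\delta_2$. The first two mergers occur in $[u,u+2\delta_2]$. After summing over $u$, the saving is $C\delta_2$.
2. *A pair is in contact at a time $u\in s+(\varepsilon/\delta_2)\mathbb N$.* The first merger saves $\varepsilon$. After summing over $u$, the saving is $C\delta_2$.
3. *The first two events do not occur, and a contact begins with relative speed at most $\varepsilon^{1/2}$.* Take $u$ just before it, in a grid of mesh $\delta_2/2$. It is the first merger, and the restriction on its boost saves $\varepsilon^{3/2}$, at a cost $C/\delta_2$.

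In each case the weight is at most $\exp(C\ell^{0.6})\delta_2$.

A pair which separates cannot meet again without an intermediate contact with a third particle. Thus, on this time interval, the contacts are isolated binary *collisions*. They last at most $\varepsilon/\delta_2$, and they are separated by at least $\delta_2$.

There are at most $n$ non-returning collisions. Put $q=\lceil\ell^{0.01}\rceil$. By the pigeonhole principle, there are $q+1$ consecutive returning collisions $e_0,\dots,e_q$ beginning in $[s+\delta_1,t_*-\delta_1]$, with at most $\ell^{0.1}$ collisions in all from $e_0$ to $e_q$.

### 8.3. Strands and decisive collisions

For a collision $c$ with incoming and outgoing relative velocities $w$ and $w'$, let $\vartheta_c$ be the length of the component of $w'$ orthogonal to $w$. Continue each incoming particle by itself if $w\cdot w'\ge0$, and by its partner otherwise. This defines *strands*. At $c$, the velocity of a strand changes by at most $\vartheta_c$, and its position is displaced by at most $C\ell\varepsilon/\delta_2$.

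For $k\ge1$, follow backward the two strands entering $e_k$, down to a time just before $e_0$. For a collision $c$ on either strand, set
$$r_c=\varepsilon\delta_2^{-2}+\sum\vartheta_{c'},$$
where $c'$ runs over the collisions on these two strands strictly between $c$ and $e_k$. The straight continuations of the two strands from just after $c$ come within $Cr_c$ of each other at the time of $e_k$. We call $c$ *decisive* if $\vartheta_c\ge\Lambda r_c$.

**The case of a decisive collision.** Suppose that $c$ is decisive for some $e_k$. It cannot lie on both strands. Indeed, they would then separate at speed at least $\Lambda r_c$ for a time at least $\delta_2$, and $\Lambda\delta_2\gg1$. Let $A$ be the outgoing straight line of the strand through $c$. Let $B$ be the straight line of the other strand at that time.

Let $e$ be the last returning collision at or before $c$. Perform the loop sweep at $e$ from a grid time $u$ with $t_e-u\in[\delta_2/2,3\delta_2/4]$. Including the choice of $u$, this saves $\varepsilon^2\delta_2^{-C}$. Resume the sweep upward. The collisions after $e$, up to and including $c$, are non-returning, so each joins two bodies. Thus $c$ is integrated by Lemma 3.1(i), whether or not $c=e$. There are two possibilities.

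*The lines $A$ and $B$ belong to the same body just after $c$.* Rotate the entry point of $c$ about the relative velocity. This preserves the measure and the earlier constraints. If $c=e$, it also preserves the condition on the boost, by Lemma 3.1(ii).

Under this rotation, $B$ moves by $O(R\varepsilon)$ relative to the collision point. Since $\Phi_R$ is radial, the velocity of $A$ runs uniformly over a circle of radius $\vartheta_c/2$. For $A$ to come within $Cr_c$ of $B$ after a time at least $\delta_2$, this velocity must lie within $C\vartheta_c/(\Lambda\delta_2)$ of a fixed line in velocity space. The proportion of the circle with this property is at most $C(\Lambda\delta_2)^{-1/2}$.

*The lines belong to different bodies.* Continue the sweep upward until just before $e_k$, and then downward. Since $e_k$ is returning, some link joins the bodies carrying $A$ and $B$. Its time is at distance at least $\delta_2$ from that of $e_k$. At that merger we apply Lemma 3.1(ii) to $A$ and $B$, with $r'=CV/\Lambda$. This saves $CV^3\Lambda^{-2}\delta_2^{-3}$.

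In both cases the weight is at most
$$\mu\exp(C\ell^{0.6})\,\varepsilon^2\delta_2^{-C}\Lambda^{-1/2},$$
which is negligible.

**The case without decisive collisions.** Choose a grid time $u$ just before $e_0$. For each $k\ge1$, the two strands of $e_k$ start from two particles at time $u$. By backward induction along the strands, the free trajectories of these particles come within
$$C(1+\Lambda)^{\ell^{0.1}}\varepsilon\delta_2^{-2}=\varepsilon^{1-o(1)}$$
of each other at the time of $e_k$.

Different values of $k$ give different pairs. Otherwise two lines would be this close at two times separated by $\delta_2$. The relative speed at the earlier collision would then be $\varepsilon^{1-o(1)}$, which was excluded in Section 8.2. The $q$ pairs therefore contain a forest $F$ with at least $q^{1/2}$ edges. We specify the times of $e_1,\dots,e_q$ up to $\delta_2/4$, at a cost $(C/\delta_2)^q$.

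Now sweep from $u$, first all the way down and then upward. This produces a binary tree whose leaves are the particles. Its nodes are links below $u$ or non-returning contacts. Their times are therefore at distance at least $\delta_2/2$ from the specified intervals.

By Lemma 3.1, conditions (T1)–(T4) hold for this tree and the forest $F$. Lemma 6.1 gives the saving
$$\omega=\eta^{c\,q^{1/2}/\log\ell},$$
which is smaller than any power of $\varepsilon$. This class is negligible too.

Summing over the $L$ windows proves Proposition 8.1. ∎

## 9. Proof of convergence

Let us first estimate $E^L_1$. The norm $\mu\|\widetilde E_1^L\|_{L^1}$ is at most the weight of the diagrams whose top is one marked particle. By (6.2), these diagrams have $d^-\ge1$. We split them into three classes.

- For $\sigma>\ell^{0.56}$, we use Proposition 6.3(b).
- For $\sigma\le\ell^{0.56}$ and $n\ge\ell^{0.9}$, we use Proposition 5.1.
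- For the remaining diagrams, we use Proposition 6.3(a).

The total weight is at most $\mu\exp(-\ell^{0.8})$.

For $E_2^L$, the disconnected diagrams are bounded by the square of this quantity. The connected ones have total weight $\mu^{1+o(1)}$, by Propositions 5.1 and 6.3(b). Together with Proposition 7.1, this gives
$$\|E_1^L\|_{L^1}+\|E_2^L\|_{L^1}\le C\exp(-\ell^{0.8}).$$
Expanding the square, we deduce
$$\mathbb E\Big|\frac1\mu\sum_{z\in X_L}\varphi(z)-\int\varphi\bar f_L\Big|^2\le C\exp(-\ell^{0.8}).$$
By Proposition 4.2, replacing $\bar f_L$ by $f(T)$ costs $CR^6/L\le C\ell^{-1/2000}$.

Outside an event of probability $C\exp(-\ell^{1/2})$, there are at most $2\mu$ particles and no cluster is removed. In that case $X_L$ is the configuration produced by $\Phi_R$. By Lemma 2.1, it lies within $\varepsilon$ of the configuration produced by $\Phi$. The exceptional event is handled by the Cauchy–Schwarz inequality. Theorem 1 is proved. ∎

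## 10. Concluding remarks

### 10.1. More slowly decaying potentials

The statement one would most like to have concerns inverse power laws, and we do not prove it. We do not reach $\exp(-|x|^a)$ either.

The double exponential is dictated by Lemma 2.1, which uses a Lyapunov exponent of size $\varepsilon^{-C}$. A bound on that exponent by a power of $|\log\varepsilon|$, valid with high probability, would be the main step towards $\exp(-|x|^a)$. For power laws there is a further obstacle. The number of relevant encounters per particle then far exceeds $|\log\varepsilon|$, so the history of one particle should involve the whole system.

### 10.2. Singular cores

The potentials of [GST] are unbounded at the origin, and Theorem 1 does not cover them. Boundedness enters through Lemma 2.1, the energy estimate (2.1), and the choice of independent initial data. A singular core would require an initial exclusion, and a record of the potential energy at the ends of the windows.
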